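# Fully Dynamic Hypergraph Minimum Cut in Subpolynomial Time

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a randomized algorithm that maintains the exact minimum cut value of an $n$-vertex hypergraph of constant rank under hyperedge insertions and deletions, in amortized time $2^{O(\log^{2/3}n\,\log\log n)}=n^{o(1)}$. The cut value is unrestricted, and parallel hyperedges are allowed. The same bound holds when every hyperedge has its own symmetric submodular cost function with bounded integer values. Under the OMv conjecture, neither symmetry nor submodularity can be dropped. To our knowledge, no $o(n)$-time algorithm was known for hypergraphs. Even for graphs, the published bounds for unrestricted cut values are $\tilde O(n^{12/13})$ in simple graphs and $\tilde O(n^{3/2})$ in multigraphs.

## 1 Introduction

The *edge connectivity* $\lambda_H$ of a hypergraph $H=(V,E)$ is the smallest number of hyperedges that meet both sides of a bipartition of $V$. The *rank* of $H$ is the largest size of a hyperedge. We study the problem of maintaining $\lambda_H$ exactly while hyperedges are inserted and deleted.

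Almost all work on this problem concerns graphs. Thorup [Tho07] obtained update time $\tilde O(\sqrt n)\cdot\mathrm{poly}(\lambda)$, and the dependence on $\lambda$ was improved in [dVC25]. Subpolynomial update time was achieved for growing ranges of $\lambda$ [JST24, EHL26], and most recently for all $\lambda\le n^{o(1)}$ [EHLZ26]. For unrestricted $\lambda$, Goranci et al. [GHN+23] obtained time $\tilde O(n)$ in simple graphs. Kenneth-Mordoch and Krauthgamer [KK26] improved this to $\tilde O(n^{12/13})$, and obtained $\tilde O(n^{3/2})$ in multigraphs.

These algorithms either pay polynomially in $\lambda$ or rely on structure specific to graphs. In particular, [KK26] uses Karger's theorem that a minimum cut crosses some tree of a packing at most twice [Kar00]. Hypergraphs of rank 3 reduce to multigraphs, but no weighted graph on four vertices has the cut function of a hyperedge of rank 4. Replacing hyperedges by cliques loses a constant factor, which is too much for Karger's theorem.

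*Can exact minimum cuts of every size be maintained quickly using only the symmetry and submodularity of the cut function?* We show that they can.

### 1.1 Results

We work with general splitting functions [VBK22]. Each hyperedge $e$ has a function $g_e:2^e\to\{0,\dots,W\}$ that satisfies $g_e(\emptyset)=0$, is *symmetric*, meaning $g_e(A)=g_e(e\setminus A)$, and is submodular. Define
$$\mathrm{cut}_H(S)=\sum_{e\in E}g_e(S\cap e),\qquad \lambda_H=\min_{\emptyset\ne S\subsetneq V}\mathrm{cut}_H(S).$$
Ordinary hypergraphs are the case $g_e(A)=1$ for all $\emptyset\neq A\subsetneq e$.

**Theorem 1.1.** *Fix constants $r$ and $W$. Let $H$ be an initially empty hypergraph on $n$ vertices that undergoes $M\le\mathrm{poly}(n)$ insertions and deletions of hyperedges of size at most $r$, with splitting functions as above. There is a randomized algorithm that, with high probability, outputs $\lambda_H$ after every update and runs in total time*
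$$(n+M)\cdot 2^{O(\log^{2/3}n\,\log\log n)}.$$

The correct output is unique, so the theorem also holds against an adversary that sees the reported values. Our bound is amortized, whereas the two bounds quoted from [KK26] are worst-case.

Both assumptions on the splitting functions are needed.

**Proposition 1.2.** *Under the OMv conjecture, if symmetry or submodularity is dropped, then no algorithm has update time $n^{1-\Omega(1)}$, even for $r=3$ and $W=1$.*

*Proof.* Dynamic strong connectivity has this lower bound [HKNS15]. Without symmetry, encode an arc $(u,v)$ by $g(A)=[u\in A,\ v\notin A]$. Then $\lambda_H>0$ exactly when the digraph is strongly connected.

Without submodularity, fix a root $z$. Encode $(u,v)$ by the hyperedge $\{z,u,v\}$ that costs 1 when $u$ is on the side of $z$ and $v$ is not. Then $\lambda_H>0$ exactly when $z$ reaches every vertex. A second instance handles the reversed digraph. ∎

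### 1.2 Related Work

**Hypergraph cuts.** Static minimum cuts of symmetric submodular functions can be found by Queyranne's algorithm [Que98] or by isolating cuts [CQ21]. Dynamic sparsifiers [GM25] give approximate answers, but a query runs a static algorithm on all $n$ vertices.

**Techniques that we use.** We follow the known plan of shrinking the graph repeatedly while checking small cuts locally [JST24, EHL26], and of rebuilding a structure after $\Theta(\lambda)$ updates [KK26]. Our decomposition adapts $j$-trees [Mad10] and their dynamic versions [CGH+20]. The Monge property of cuts along two paths is central to [MN20]. Our structure for maintaining it is in the spirit of dynamic convex bipartite matching [BGHK07]. The chains in Section 5 are an approximate, local analogue of the cycles in Cunningham's decomposition [Cun83].

## 2 Technical Overview

We run the algorithm for $O(\log n)$ guesses $\Lambda$ of the connectivity. Fix one guess. A *target* is a minimum cut $S$ of $H$ at a fixed time $t$ that satisfies $\Lambda\le\mathrm{cut}_H(S)\le1.01\Lambda$. Every number we compute will be the value of an actual cut. Hence it suffices to find a given target with probability $n^{-o(1)}$ and to run many copies.

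We first maintain an auxiliary graph in which $S$ crosses a constant number $j$ of edges. We then shrink this graph repeatedly, by contracting some parts and replacing others by single edges, called links. A link records several ways for a cut to pass through the part that it replaces.

In general, one would have to optimize over $j$ interacting links. Our main observation is that this is unnecessary. After guessing a little information about the boundary of a part, one of three cases holds.

- If $S$ pays at most $0.4\Lambda$ inside the part, then there are few such cheap ways to cut it, and we guess the right one. The reason is that the difference of two of them is itself a cut of $H$.
- If $S$ pays at most $0.7\Lambda$, then the cheap ways are nested, and we store them in an array.
- If $S$ pays more, then every other part falls under the first case.

Since $S$ pays at most $1.01\Lambda$ in total, we optimize over at most two arrays, or over one link of the third kind. Two arrays form a Monge table, which is easy to maintain under unit updates.

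Throughout, $k=2^{\lceil\log^{2/3}n\rceil}$, the constant $j$ is fixed by Lemma 2.4, and $\gamma=\mathrm{polylog}(n)$ is fixed by Lemma 3.1. We assume that $n$ is large. A set *splits* a hyperedge if it contains some but not all of its vertices.

### 2.1 Networks

**Definition 2.1 (Network).** A *network* for $H$ is a connected loopless multigraph, whose vertices and edges are called *nodes* and *links*, together with the following data.

1. Each node $x$ *owns* a nonempty set $V(x)$, and each link $a$ owns a possibly empty set $V(a)$. These sets partition $V$.
2. Each link $a$ has ends $s_a,t_a$ and a nonempty family of *states* $A\subseteq V(a)$. Its *kind* is *rigid* (one state), *rail* (the states form a chain), or *bundle* (no restriction).
3. Each hyperedge has exactly one of three roles.
   - It is *inner* to one link $a$, and lies in $V(s_a)\cup V(a)\cup V(t_a)$.
   - It is *hidden*, and either lies in one node, or lies in some $V(a)$ and is split by no state of $a$.
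   - It is *explicit*, and does not lie in one node.

The *weight* of a state $A$ of $a$ is the cut value of $V(s_a)\cup A$ in the inner hyperedges of $a$.

For a set $X$ of nodes, $\delta(X)$ denotes the links leaving $X$, and the *volume* of $X$ is the sum of its degrees. We write $V[X]$ for the vertices owned by the nodes of $X$ and by the links inside $X$.

A *coloring* of $X$ is a subset $\sigma\subseteq X$. It *cuts* the links inside $X$ that have exactly one end in $\sigma$. A *configuration* is a coloring together with a state for each cut link. We identify it with the set $U\subseteq V[X]$ consisting of $V[\sigma]$ and, for each cut link $a$ with state $A$, the set $A$ if $s_a\in\sigma$ and $V(a)\setminus A$ otherwise.

For a configuration $U$ of the whole network,
$$\mathrm{cut}_H(U)=(\text{total weight of the chosen states})+(\text{cut value of $U$ in the explicit hyperedges}).\tag{1}$$

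A coloring is *admissible* if it cuts at most $j$ links, and the non-rigid cut links are either at most two rails or a single bundle.

**Definition 2.2 (Representation).** A network *represents* a target $S$ if $S$ is a configuration whose coloring $\sigma$ satisfies the following.

1. Both $\sigma$ and its complement induce connected subgraphs, and $\sigma$ cuts at most $j$ links.
2. The kind of each cut link *matches* the weight $w$ of its chosen state: it is rigid if $w\le0.4\Lambda$, a rail if $0.4\Lambda<w\le0.7\Lambda$, and a bundle if $w>0.7\Lambda$.

By (1) these weights sum to at most $1.01\Lambda$, so $\sigma$ is admissible.

A network is *$\beta$-bounded* if:

- **(B1)** each set $V(a)$ meets at most $\beta\Lambda$ explicit hyperedges; and
- **(B2)** for every node set $X$, the set $V[X]$ splits at most $\beta\Lambda|\delta(X)|$ explicit hyperedges.

Applying (B2) to single nodes shows that there are at most $3\beta\Lambda$ explicit hyperedges per link.

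**Definition 2.3 (Dynamic network).** A dynamic network is initially built, and then changes after each update of $H$, by a batch of the following operations.

- *Touch* a node, which means creating it, deleting it, or changing its vertex set. This costs $\Lambda$.
- Insert or delete a link, which also touches its ends. This costs $\Lambda$.
- Insert or delete an explicit or inner hyperedge. This costs $1$.

A link arrives with a data structure that already accounts for its inner hyperedges (Section 4). Its vertex set, states and kind stay fixed while it exists.

A hyperedge is given by the *addresses* of its vertices. An address names the owner of the vertex. If the owner is a link, it also includes the vertex's address in the network from which that link was built. For an inner hyperedge, a vertex outside the link is described only by the end that owns it. An explicit hyperedge is deleted and reinserted whenever one of its addresses changes.

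We speak of an *$(N,C,\beta)$-network* if after every batch it is $\beta$-bounded and has at most $N$ links, its total cost is at most $C$, and $C\ge\Lambda N$.

### 2.2 Proof of the Main Theorem

The following two lemmas are proved in Appendix A and Section 6.

**Lemma 2.4 (Initial network).** *There is a constant $j$ for which the following holds. If $M\ge n$ and $1\le\Lambda\le rWM/n$, then with high probability one can maintain an $(\tilde O(M/\Lambda),\tilde O(M),\gamma)$-network in total time $\tilde O(M)$. It represents any given target with probability $\Omega(1)$.*

**Lemma 2.5 (Reduction).** *Given an $(N,C,\beta)$-network with $N\le \mathrm{poly}(n)$ and $\gamma\le\beta\le k$, one can maintain:*

1. *a number $\mu$ that is either $\infty$ or the value of a cut of the current hypergraph; and*
2. *if $N>k$, a $(\beta^{O(1)}N/k,\ \beta^{O(1)}C,\ 7\gamma\beta)$-network.*

*The total time is $k^{O(1)}C$. The time and size bounds hold with high probability. If the input represents a target $S$, then with probability $\beta^{-O(1)}$, either $\mu=\mathrm{cut}_H(S)$ at time $t$, or $N>k$ and the output represents $S$.*

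*Proof of Theorem 1.1.* By doubling and replaying the updates, we may assume that a bound $M\ge n$ is known. Dynamic connectivity [HLT01] detects whether $\lambda_H=0$. Otherwise $1\le\lambda_H\le rWM/n$, as some vertex lies in at most $rM/n$ hyperedges. We use all guesses $\Lambda=1.01^i$ in this range.

For each guess, start from Lemma 2.4. Apply Lemma 2.5 repeatedly, with fresh randomness, ending with an application in which $N\le k$. After $\ell$ applications, $\beta=(\log n)^{O(\ell+1)}$. For $\ell=O(\log^{1/3}n)$ this is $k^{o(1)}$, so each application divides $N$ by at least $\sqrt k$. The number of levels is thus $d=O(\log^{1/3}n)$.

The product of all the factors $\beta^{O(1)}$ is
$$P=(\log n)^{O(d^2)}=2^{O(\log^{2/3}n\,\log\log n)}.$$
One copy of the algorithm therefore takes time $\tilde O(M)\cdot Pk^{O(1)}$, and finds the value of a given target with probability $\Omega(1/P)$. Run $O(P\log n)$ independent copies, and output the smallest $\mu$ over all guesses, copies and levels. The output is never below $\lambda_H$. A union bound over the updates completes the proof. ∎

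### 2.3 Future Work

**Unbounded rank.** Our algorithm retains every minimum cut with probability $n^{-o(1)}$. A single hyperedge of rank $r$ already has $2^{r-1}-1$ minimum cuts, so a polynomial dependence on $r$ seems to need another idea.

**Stronger guarantees.** We leave open whether Theorem 1.1 can be made deterministic, worst-case, or polylogarithmic.

## 3 Preliminaries

For a collection $I$ of hyperedges, $\mathrm{cut}_I$ denotes its cut function. Applying submodularity to $A$ and $V\setminus B$ gives *posimodularity*:
$$\mathrm{cut}_I(A\setminus B)+\mathrm{cut}_I(B\setminus A)\le\mathrm{cut}_I(A)+\mathrm{cut}_I(B).\tag{2}$$

We may assume that $g_e(A)\ge1$ whenever $\emptyset\ne A\subsetneq e$. Indeed, suppose that $g_e(A)=g_e(e\setminus A)=0$. For every $B\subseteq e$, submodularity gives
$$g_e(B\cap A)+g_e(B\setminus A)\ \ge\ g_e(B)\ \ge\ g_e(B\cap A)+g_e(B\cup A)\ \ge\ g_e(B\cap A)+g_e(B\setminus A).$$
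So $e$ can be replaced by two hyperedges, $A$ and $e\setminus A$, whose functions are again symmetric and submodular. Hyperedges of size one are ignored.

We use the deterministic algorithms of [HLT01], which maintain connected components and minimum spanning forests in polylogarithmic amortized time.

**Low-congestion trees.** Given a spanning tree of a multigraph, call a tree edge *heavy* if its fundamental cut has more than $\gamma$ edges, and *light* otherwise. The next lemma is a standard use of multiplicative weights, as in [Mad10].

**Lemma 3.1.** *For a sufficiently large $\gamma=\mathrm{polylog}(n)$, the following holds. Given a connected multigraph with $N\le\mathrm{poly}(n)$ edges, one can sample in time $\tilde O(N)$ a spanning tree such that each edge is a heavy tree edge with probability at most $1/(4j)$.*

*Proof.* For any positive lengths $\ell$, one can find a spanning tree $T$ of polylogarithmic average stretch in near-linear time [EEST08]. Apply this after replacing each edge $a$ by $\lceil N\ell(a)/\sum\ell\rceil$ parallel copies. For some $\gamma_0=\mathrm{polylog}(n)$ we get
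$$\sum_{a\in T}\ell(a)\cdot|\text{fundamental cut of }a|=\sum_{uv}\mathrm{dist}_T(u,v)\le\gamma_0\sum_a\ell(a).$$
Hence the heavy edges have at most a $\gamma_0/\gamma$ fraction of the total length.

Start with unit lengths and run $L=\lceil8j\log_2(2N)\rceil$ rounds. In each round, compute such a tree and double the lengths of its heavy edges. The final total length is at most $Ne^{L\gamma_0/\gamma}$. So each edge is heavy in at most $\log_2N+1.5L\gamma_0/\gamma$ rounds, which is at most $L/(4j)$ when $\gamma\ge12j\gamma_0$. Output the tree of a random round. ∎

## 4 Evaluating Cuts

All data structures in this section are trees updated by path copying. Making an independent copy of one takes constant time.

An *evaluator* for an admissible coloring $\sigma$ holds a collection $I$ of hyperedges, initially empty. It maintains the minimum, over configurations $U$ with coloring $\sigma$, of $\mathrm{cut}_I(U)$ plus the weights of the chosen states. It supports insertions and deletions in $I$ and in the inner hyperedges of the cut links.

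Links are stored as follows. Section 5 constructs these structures from those of the previous level.

- A rigid link or a rail stores the weights of its states, of which there are at most $n+1$, in a balanced tree. The tree supports range addition, range minimum, reversal, splitting and concatenation. Given the address of a vertex, the link finds the first state containing it in time $k^{O(1)}$.
- A bundle stores $k^{O(1)}$ evaluators over the network from which it was built. Its states are their configurations. Each bundle of that network is cut in at most one of these evaluators.

**Lemma 4.1.** *Let $u,v$ be integer arrays of length at most $n+1$, stored as above. One can maintain the minimum over $p,q$ of $u(p)+v(q)$ plus a sum of terms of the forms*
$$\pm[p\ge p_0],\qquad\pm[q\ge q_0],\qquad-[p\ge p_0][q\ge q_0].$$
*Initialization, and each insertion or deletion of a term, take worst-case time $\mathrm{polylog}(n)$.*

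*Proof.* Write the terms of the last two forms as $-c\,[p\ge p_0][q\ge q_0]$, where $c=1$, or $c=-1$ and $p_0=1$. For a dyadic interval $J$ of columns, let $F_J(p,q)$, for $q\in J$, be $v(q)$ plus those of these terms with $q_0\in J$. Let $m_J(p)=\min_{q\in J}F_J(p,q)$. Let $c_J(p)$ be the sum of $c$ over the terms with $q_0\in J$ and $p_0\le p$. If $J$ has left and right halves $J_1,J_2$, then
$$m_J(p)=\min\{m_{J_1}(p),\ m_{J_2}(p)-c_{J_1}(p)\}.\tag{3}$$
We store $c_J$ and $m_J-\min_Jv$ by their nonzero consecutive differences, in trees that support prefix sums. Initially all these trees are empty and are not allocated.

The table $F_J$ is submodular (Monge), so the largest minimizer of row $p$ is nondecreasing in $p$. Subtracting $[p\ge p_0][q\ge q_0]$ lowers $m_J(p)$ by one exactly when $p\ge p_0$ and this minimizer is at least $q_0$. These rows form a suffix. Adding the product reverses such a subtraction, so it raises $m_J$ by one on a suffix.

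An update affects $O(\log n)$ intervals, which we process from the bottom up. For each, we find the suffix by binary search, comparing the stored value of $m_J$ with (3). Finally, we keep $u+m_J$, for the full interval $J$, in a copy of the tree of $u$. Changes to this $m_J$ and terms of the first form are range additions to it. ∎

**Lemma 4.2.** *An evaluator can be created and updated in time $k^{O(1)}$. The same bound holds for updating the inner hyperedges of a link.*

*Proof.* The evaluator copies the structures of the cut links. The coloring fixes the side of every vertex outside the cut rails and the cut bundle. We treat an update to an inner hyperedge like an update to $I$, by adding or subtracting its contribution.

Suppose that two rails are cut. Order their states so that the configuration $U(p,q)$ grows with $p$ and $q$. A hyperedge $e$ contributes $g_e(e\cap U(p,q))$. This is a bounded submodular function of $(p,q)$ that changes only at $O(1)$ thresholds, so it is a sum of $O(1)$ terms as in Lemma 4.1. An inner hyperedge of a rail depends on one coordinate only, so it can be subtracted even if it predates the evaluator. The cases of one rail or none are simpler, and also cover updates to a rail or a rigid link.

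Suppose that a bundle $a$ is cut. Replace each vertex of $e$ outside $V(a)$ by the end of $a$ on the same side. This preserves symmetry and submodularity. If $e$ avoids $V(a)$, its contribution is a constant. Otherwise, pass it to the copy of $a$.

A bundle passes an update to all its evaluators. This recurses only into bundles that own a vertex of $e$, and into each of them at most once. The recursion thus consists of at most $r$ paths of length at most $d$, and each step takes time $k^{O(1)}$. ∎

## 5 Compressing a Part of the Network

Let $X$ be a connected node set in a $\beta$-bounded network, with volume at most $k$ and $1\le|\delta(X)|\le2\gamma$. Its *ports* are its nodes incident to $\delta(X)$. Define:

- $I$, the explicit hyperedges contained in $V[X]$, together with the inner hyperedges of the links inside $X$;
- $O$, the explicit hyperedges split by $V[X]$.

By (B2), $|O|\le2\gamma\beta\Lambda$. An operation *hits* $X$ if it changes $I$ or $O$. Let $\varepsilon=1/(100W)$.

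A *gadget* for $X$ is one of the following two objects.

- A single node that owns $V[X]$.
- Two nodes $s_X,t_X$ and one link between them. The two nodes are obtained by partitioning the ports and merging each part. The link owns the rest of $V[X]$ and has inner hyperedges $I$. Its states are sets $U\setminus V(s_X)$, where $U$ is a configuration of $X$ that contains exactly the ports merged into $s_X$.

The weight of such a state is $\mathrm{cut}_I(U)$.

**Lemma 5.1.** *One can build a random gadget for $X$ in time $k^{O(1)}\Lambda$ with the following property. Suppose that the network represents a target $S$ at the same or a later time $t$, and that $X$ has ports on both sides of $S$. Suppose also that in between, no node of $X$ is touched and at most $\varepsilon\Lambda$ operations hit $X$. Then, with probability $\beta^{-O(1)}$, the configuration $S\cap V[X]$ is a state of the gadget's link, and the link's kind matches its weight at time $t$.*

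### 5.1 Construction

We consider only colorings of $X$ that cut at most $j$ links. Each is determined by its cut links up to complement, so there are $k^{O(1)}$ of them. A configuration is *simple* if its cut links are rigid, except for at most one rail. There are $\mathrm{poly}(n)$ simple configurations. The *trace* of a set on $Y$ is its intersection with $Y$.

First, choose uniformly one of the distinct traces of the colorings on the ports. From now on, consider only colorings with this trace. Next, choose one of the three kinds uniformly and proceed as below. If the trace is trivial, no state is produced, or the check below fails, output a single node.

We need one more definition. For a bundle $a$ inside $X$, obtain $I_a$ from $I$ by removing the inner hyperedges of $a$ and the explicit hyperedges that meet $V(a)$. A coloring is *plausible for $a$* if it cuts $a$, its other cut links are rigid, and its configurations $U$ satisfy $\mathrm{cut}_{I_a}(U)\le0.41\Lambda$. This value does not depend on the state of $a$. We also allow $a=\bot$, in which case $I_\bot=I$ and all cut links must be rigid.

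**Rigid.** Choose uniformly a coloring that is plausible for $\bot$. Its configuration is the only state.

**Rail.** Sample $O(\gamma\beta\log n)$ hyperedges from $O$, with replacement, and let $Y$ be their vertices in $V[X]$. Choose uniformly one of the distinct traces of the simple configurations on $Y$. Call a simple configuration $U$ *low* if it has this trace and $\mathrm{cut}_I(U)\le0.71\Lambda$.

The simple configurations with a given coloring form a chain. The *run* of this coloring is the part of the chain from its first low member to its last. Sort the nonempty runs by the number of nodes in their colorings. Check that the last member of each run is contained in the first member of the next. The states are the members of the runs, in this order.

**Bundle.** Take all admissible colorings that cut no bundle. In addition, for each bundle $a$ inside $X$, take one uniformly random coloring that is plausible for $a$, if there is one. Create an evaluator for each of these colorings, and insert into it the explicit hyperedges of $I$.

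**Running time.** By boundedness, $O(k\beta\Lambda)$ explicit hyperedges meet $V[X]$. For each coloring, we add their contributions to a copy of the cut rail, or to a single number. This gives all the values needed above. A trace on $Y$ restricts a rail to an interval, and the ends of a run are found by range-minimum searches. To test containment, we compare the two colorings and, if they cut the same rail, the two positions on it.

The new weight array is a concatenation of $k^{O(1)}$ pieces of these copies. To find the first state containing a vertex, we make at most one recursive query, to the link that owned it, and then scan the runs. Hence the gadget is built in time $k^{O(1)}\Lambda$ and meets the requirements of Section 4.

### 5.2 Analysis

We now prove the probability bound of Lemma 5.1. Unless stated otherwise, $I$ and $O$ refer to the time of construction. Until time $t$, each value of $\mathrm{cut}_I$ or $\mathrm{cut}_{I\cup O}$ changes by at most $W\varepsilon\Lambda=0.01\Lambda$.

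**Claim 5.2.** *If configurations $U,U'$ agree on the ports and $U\setminus U'\ne\emptyset$, then $\mathrm{cut}_{I\cup O}(U\setminus U')\ge0.99\Lambda$.*

*Proof.* The set $U\setminus U'$ avoids the ports, so it is a proper subset of $V$. It splits no hidden hyperedge, and avoids the inner hyperedges of all links that are not inside $X$. At time $t$, its value in $I\cup O$ thus equals its value in $H$, which is at least $\lambda_H\ge\Lambda$. ∎

**Claim 5.3.** *The colorings of $X$ have $O(z)^j$ traces on any $z\ge1$ nodes. The simple configurations have $O(z)^{j+1}$ traces on any $z\geq1$ vertices.*

*Proof.* In a spanning tree of $X$, the $z$ nodes span a subtree that consists of $O(z)$ paths between these nodes and branching nodes. A trace is determined by the color of one node and by the paths that contain an odd number of cut links. There are at most $j$ such paths.

For vertices, apply this to the nodes that own them and the ends of the links that own them. This determines the trace except on the cut rail, where at most $z+1$ options remain. ∎

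**Claim 5.4.** *For every $a$, including $\bot$, at most $\beta^{O(1)}$ colorings are plausible for $a$.*

*Proof.* If $a\ne\bot$, fix the color of $s_a$, losing a factor of two, and fix one state of $a$. Each plausible coloring now gives one configuration. Let $O_a$ consist of $O$ and the explicit hyperedges that meet $V(a)$, with $O_\bot=O$. By (B1), $|O_a|\le(2\gamma+1)\beta\Lambda$.

Take two such configurations $U\neq U'$, say with $U\setminus U'\ne\emptyset$. This difference avoids $a$ and its ends, and hence avoids the inner hyperedges of $a$. By (2), its value in $I_a$ is at most $0.82\Lambda$. By Claim 5.2, it therefore meets at least $0.17\Lambda/W$ hyperedges of $O_a$.

There are $\mathrm{poly}(n)$ pairs $U,U'$. So the vertices of $O(\gamma\beta\log n)$ random members of $O_a$ distinguish all pairs with positive probability. The link $a$ has a fixed state and can be treated as rigid, so Claim 5.3 bounds the number of configurations. ∎

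*Proof of Lemma 5.1.* Let $U^*=S\cap V[X]$, and let $w$ be the value of $\mathrm{cut}_I(U^*)$ at time $t$. The states that $S$ chooses on the links inside $X$ have total weight at most $w$. By Claim 5.3, with probability $\beta^{-O(1)}$ we choose the trace of $U^*$ on the ports and the kind that matches $w$. Condition on this event.

*Case 1: $w\le0.4\Lambda$.* By Definition 2.2, all links that $U^*$ cuts are rigid. So its coloring is plausible for $\bot$, and Claim 5.4 applies.

*Case 2: $0.4\Lambda<w\le0.7\Lambda$.* Now $U^*$ cuts no bundle and at most one rail, so it is simple. Since $|O|\le2\gamma\beta\Lambda$, the following holds with probability at least $1/2$: any two simple configurations whose symmetric difference meets at least $\varepsilon\Lambda$ hyperedges of $O$ have different traces on $Y$. Given this, we choose the trace of $U^*$ with probability $\beta^{-O(1)}$ by Claim 5.3. Then $U^*$ is low.

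Suppose that two low configurations $U,U'$ are not nested. Claim 5.2 and (2) give
$$1.98\Lambda\le\mathrm{cut}_{I\cup O}(U\setminus U')+\mathrm{cut}_{I\cup O}(U'\setminus U)\le2\cdot0.71\Lambda+2W\varepsilon\Lambda=1.44\Lambda,$$
a contradiction. Hence the low configurations form a chain. Since nodes own nonempty sets, the colorings grow along this chain, and configurations with equal colorings are consecutive. The check therefore succeeds, and $U^*$ is a state.

*Case 3: $w>0.7\Lambda$.* The coloring of $U^*$ is admissible. If it cuts no bundle, it is always taken. Otherwise it cuts one bundle $a$, and its other cut links are rigid. At time $t$, the inner hyperedges of $a$ contribute more than $0.7\Lambda$ to $\mathrm{cut}_H(S)\le1.01\Lambda$. At the time of construction we thus have $\mathrm{cut}_{I_a}(U^*)\le0.32\Lambda$. So the coloring is plausible for $a$, and Claim 5.4 applies. ∎

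## 6 Reducing the Network

This section proves Lemma 2.5.

If $N\le k$, we keep an evaluator, holding all explicit hyperedges, for each admissible coloring of the network that cuts at least one link. We rebuild these evaluators after every batch that touches a node, in time $k^{O(1)}\Lambda$. By (1), their minimum is the required number $\mu$.

Assume now that $N>k$, and let $\tau=\lceil N/k\rceil$. We work in *phases*. When a batch would bring the input cost of the current phase above $\Lambda\tau$, we start a new phase from the network after that batch. There are at most $1+C/(\Lambda\tau)$ phases, and each has $O(\tau)$ touches and link operations. Links present at the start of a phase are called *old*. A link that is deleted and reinserted counts as new.

### 6.1 Algorithm

**Local cuts.** At the start of a phase, list all connected node sets $X$ of volume at most $2jk$ that form an admissible coloring of the network and have $\delta(X)\neq\emptyset$. Such a set can be explored from any of its nodes, given which of the scanned links leave it. At most $j$ links leave it, so each node lies in $k^{O(1)}$ of these sets, and they can be listed in time $k^{O(1)}$ per node.

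For each $X$, keep an evaluator holding the explicit hyperedges that meet $V[X]$ or the vertex set of a link in $\delta(X)$. Discard it when a node of $X$ is touched. Each hyperedge operation affects $k^{O(1)}$ evaluators. Let $\mu$ be the minimum of their values. By (1), it is $\infty$ or the value of a cut.

**Cells.** Sample a spanning tree $T$ of the network by Lemma 3.1. Contracting its heavy links gives a tree $\bar T$, whose vertices we call *blobs*. Root $\bar T$ arbitrarily.

We maintain a growing set $Z$ of blobs that contains the root and is closed under lowest common ancestors. Initially, choose $O(\tau)$ blobs so that every component of $\bar T-Z$ has volume at most $k$. A greedy bottom-up pass achieves this. When a node is touched, add its blob to $Z$ and restore closure. Thus $|Z|=O(\tau)$ throughout.

The node sets of the components of $\bar T-Z$ are called *cells*, and all other nodes are called *hubs*. Nodes created during the phase are hubs. A cell is attached to $Z$ by one or two light tree links, and is accordingly *one-sided* or *two-sided*. None of its nodes has been touched, so at most $2\gamma$ links leave it. Two cells are *adjacent* if a link joins them.

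**Classes.** Let $D$ consist of the deleted tree links, the light tree links between two blobs of $Z$, and the tree links that attach two-sided cells. The last two types are exactly the links of $\bar T$ that are incident to $Z$ and lie on a path between blobs of $Z$. So $D$ only grows, and $|D|=O(\tau)$.

At the start of the phase, put each old link into a set $\Sigma$ independently with probability $1/(20j\gamma)$. The *classes* are the connected components formed by $T\setminus D$ and the undeleted links of $\Sigma$. Each new node is its own class. Classes can only split, and every cell lies within one class.

A link is *crossing* if its ends lie in different classes. A cell is *active* if it is within distance $2j$, in the adjacency graph of the cells, of a cell incident to a crossing link.

**The output network.** Replace each active cell by a gadget from Lemma 5.1. Rebuild the gadget whenever more than $\varepsilon\Lambda$ operations have hit the cell since it was last built.

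In each class, merge the nodes outside the active cells, together with the links between them, into one *class node*. All remaining links survive with their states. Hyperedges that lie in a class node or in a single-node gadget become hidden. The hyperedges $I$ of any other gadget become inner to its link. All other hyperedges keep their roles. The result is a network.

### 6.2 Size and Running Time

**Claim 6.1.** *The output is $7\gamma\beta$-bounded.*

*Proof.* Property (B1) is inherited by the surviving links. For the link of a gadget it follows from $|O|\le2\gamma\beta\Lambda$.

For (B2), let $X'$ be a set of output nodes with $h$ leaving links. Call an active cell *partial* if exactly one end of its gadget's link is in $X'$. There are at most $h$ partial cells. Let $X$ consist of the input nodes in the class nodes of $X'$ and in the cells whose gadgets lie entirely in $X'$.

Each link in $\delta(X)$ either leaves $X'$ or is incident to a partial cell, so $|\delta(X)|\le(2\gamma+1)h$. The sets $V[X']$ and $V[X]$ differ only on the partial cells and the links leaving them. For each partial cell, these meet at most $4\gamma\beta\Lambda$ explicit output hyperedges. Hence $V[X']$ splits at most $(6\gamma+1)\beta\Lambda h$ explicit hyperedges. ∎

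**Claim 6.2.** *With high probability, throughout a phase the output has $\beta^{O(1)}\tau$ links. The phase has output cost $\beta^{O(1)}\Lambda\tau$ and takes time $k^{O(1)}\Lambda\tau$.*

*Proof. Crossing links.* We use the sampling argument of [KKT95]. The final set $D$ and the deleted links do not depend on $\Sigma$. Start from the $|D|+1$ components of $T\setminus D$ and scan the old links that are never deleted. Reveal whether a link is in $\Sigma$ only if it joins two current components, and merge them if it is.

There are at most $|D|$ merges. So with high probability, $O(\gamma\tau\log n)$ links are revealed, and only these can be crossing at the end. Classes only split, and $O(\tau)$ links are inserted or deleted. Therefore $O(\gamma\tau\log n)$ links are ever crossing.

*Active cells.* Each cell is adjacent to at most $2\gamma$ others. So at any time there are $\gamma^{O(1)}\tau$ active cells and output links.

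A cell ceases to be active only when it, or a cell within distance $2j$ of it, is broken up by an addition to $Z$. There are thus $\gamma^{O(1)}\tau$ deactivations, and hence also $\gamma^{O(1)}\tau$ activations. Each hyperedge operation hits at most $r$ cells, so gadgets are rebuilt $O(\tau)$ times.

*Output cost.* Call each of the following an *event*: an input touch or link operation, a split of a class, a link becoming crossing, and the installation, rebuilding or removal of a gadget. There are $\gamma^{O(1)}\tau$ events. Each affects $O(\gamma)$ output nodes and links. By boundedness, it affects $O(\gamma\beta\Lambda)$ explicit hyperedges that meet these links or the cell concerned.

The output changes in three other ways.

1. Each input hyperedge operation causes $O(1)$ output operations.
2. Hyperedges become explicit when a class splits. A hyperedge ceases to be explicit only through an event or an input operation, and the final output has $\beta^{O(1)}\Lambda\tau$ explicit hyperedges. So $\beta^{O(1)}\Lambda\tau$ hyperedges are ever explicit.
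3. When a class splits, the part with fewer nodes gets a new name, and the output links and hyperedges that refer to it are reinserted. Each node is renamed $O(\log n)$ times. Reinserting a link, with the hyperedges that meet it, costs $O(\beta\Lambda)$.

The total cost is $\beta^{O(1)}\Lambda\tau$. This also covers creating the output at the start of the phase and deleting it at the end.

*Time.* A phase sees $O(\beta\Lambda N)=k^{O(1)}\Lambda\tau$ input links and explicit hyperedges. We maintain the classes by [HLT01]. After a split, we scan the renamed nodes, their links, and the explicit hyperedges that meet either. Each item is scanned $O(\log n)$ times.

After an addition to $Z$ or a new crossing link, we recompute the nearby cells and their activity in time $k^{O(1)}$. Each gadget takes time $k^{O(1)}\Lambda$ to build. Each hyperedge operation takes time $k^{O(1)}$ by Lemma 4.2. ∎

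### 6.3 Preserving the Target

Suppose that the input represents a target $S$ at time $t$, with coloring $\sigma$. We refer to the two sides of $\sigma$ as colors. Call a cell *dirty* if it contains an end of a cut link, and *clean* otherwise. There are at most $2j$ dirty cells. A clean cell has a single color, which it shares with the hubs that it is attached to in $T$.

**Claim 6.3.** *If one side of $\sigma$ contains no hub, then $\mu=\mathrm{cut}_H(S)$.*

*Proof.* This side lies in the dirty cells, so its volume is at most $2jk$. It is connected and admissible, and none of its nodes has been touched. So it was listed at the start of the phase, and its evaluator still exists. The value of that evaluator is at most $\mathrm{cut}_H(S)=\lambda_H$. ∎

**Claim 6.4.** *If both sides of $\sigma$ contain hubs, then with probability at least $1/2$, every class node consists of nodes of one color.*

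*Proof.* By Lemma 3.1, with probability at least $3/4$ no cut link is a heavy link of $T$. At most $j+4j\gamma\le5j\gamma$ links are cut or leave a dirty cell. These links do not depend on $\Sigma$, so with probability at least $3/4$ none of them is in $\Sigma$. Assume that both events hold.

A component of $T\setminus D$ is either a two-sided cell, or a set of hubs joined by heavy links, together with attached one-sided cells. Give each component, other than a dirty two-sided cell, a *base color*. This is the common color of its hubs, or the color of the clean cell. Every node outside the dirty cells has the base color of its component.

An undeleted link of $\Sigma$ that joins two components is uncut, and its ends lie outside the dirty cells. It therefore joins components with the same base color. So every class is either a single dirty two-sided cell or has a well-defined base color. The base color of a new node is its own color.

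Call a node *deviant* if its class has no base color, or if its color differs from that base color. Deviant nodes lie in dirty cells. It suffices to show that they lie in active cells.

Let $x$ be deviant. Its side of $\sigma$ is connected, so it contains a path from $x$ to a hub. Let $y$ be the first node on this path that is not deviant, and let $y'$ be its predecessor. These two nodes have the same color and only $y'$ is deviant, so they lie in different classes. Thus the link $y'y$ is crossing. The path from $x$ to $y'$ stays within the at most $2j$ dirty cells. Hence the cell of $x$ is active. ∎

### 6.4 Putting It All Together

*Proof of Lemma 2.5.* Summing Claim 6.2 over the phases, and using Claim 6.1 and $C\ge\Lambda N$, gives the time and size bounds.

Let the input represent $S$. By Claims 6.3 and 6.4, with probability at least $1/2$ either $\mu=\mathrm{cut}_H(S)$, or both sides contain hubs and every class node has one color. Consider the second case.

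If an active cell has one color, then any gadget for it is consistent with $S$. Every other active cell contains a cut link, so there are at most $j$ of them. Each has ports of both colors, because both sides of $\sigma$ are connected and contain hubs. The times at which gadgets are built do not depend on the gadgets' random choices. So Lemma 5.1 succeeds for all these cells with probability $\beta^{-O(1)}$.

In that event, $S$ is a configuration of the output. Its cut links are the surviving cut links and one link for each two-colored active cell. There are at most $j$ of them, and their kinds match their weights.

Finally, a path within one side of $\sigma$ enters and leaves a cell through ports of the same color. In the gadget, these ports are merged or are joined by an uncut link. So both sides remain connected, and the output represents $S$. ∎

## Appendix A: The Initial Network

*Proof of Lemma 2.4.* Let $G$ be the multigraph obtained by replacing every hyperedge with a clique. Every cut $A$ satisfies
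$$\mathrm{cut}_H(A)/W\le|\delta_G(A)|\le r^2\,\mathrm{cut}_H(A).$$

**Construction.** Form $G'$ by making $c=\Theta(\log n)$ copies of each edge of $G$ and keeping each copy independently with probability $1/\Lambda$. Maintain a greedy packing $T_1,\dots,T_L$ of $G'$, where $L=\Theta(\log^2n)$. Here $T_i$ is a minimum spanning tree when the weight of an edge is its *load*, the number of earlier trees that contain it. Ties are broken by a fixed order. A fixed spanning path of infinite weight ensures that the trees always span $V$.

Fix a uniformly random index $i$. Independently, let $R$ contain each edge of $G$ with probability $1/(2\Lambda)$. The nodes of the network are the single vertices. Its links are the edges of $T_i$ and $R$. They are rigid, own no vertices, and have no inner hyperedges. All hyperedges are explicit.

**Cost.** As observed in [TK00], an update to $G'$ causes $O(L^2)$ changes to the packing. Indeed, inserting or deleting an edge directly changes one other edge in each tree. Changing one load by one causes at most one exchange in the next tree, after which again only one load has changed by one.

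With high probability, $G'$ and $R$ undergo $\tilde O(M/\Lambda)$ updates. Since $n=O(M/\Lambda)$, the bounds on links, cost and time follow from [HLT01].

**Boundedness.** Property (B1) is trivial. For (B2), fix a time and condition on $T_i$. At most $2n^h$ vertex sets are crossed by exactly $h$ edges of $T_i$. By a Chernoff bound and a union bound, with high probability every cut $A$ satisfies
$$|\delta_G(A)|\le O(\Lambda)\cdot\bigl(|\delta_R(A)|+|\delta_{T_i}(A)|\log n\bigr).$$
The number of hyperedges split by $A$ is at most $|\delta_G(A)|$. So the network is $O(\log n)$-bounded, and hence $\gamma$-bounded.

**Few cut links.** Fix a target $S$. Karger's sampling theorem [Kar99] states that if the expected minimum cut of a sampled graph is at least a sufficiently large multiple of $\log n$, then with high probability all cuts are within a factor $1\pm\frac12$ of their expectations. Hence $G'$ has connectivity $\kappa\ge c/(2W)$, and $|\delta_{G'}(S)|\le2r^2c$.

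In a $\kappa$-edge-connected graph, a minimum spanning tree has at most a $2/\kappa$ fraction of the total weight, for any nonnegative weights. To see this, fix a threshold. If the edges below it form $p\ge2$ components, then the tree has $p-1$ of the remaining edges, while the graph has at least $\kappa p/2$.

Apply this to the weights $2^{\mathrm{load}}$. Their sum grows by a factor of at most $1+2/\kappa$ with each tree. So every final load is at most $\log_2|E(G')|+3L/\kappa=O(\log n)$. The trees therefore contain $O(\log^2n)=O(L)$ edges of $\delta_{G'}(S)$ in total. By Markov's inequality, there is a constant $j$ such that $T_i$ crosses $S$ at most $j$ times with probability at least $1/2$.

**Connected sides.** Condition on such a tree. Removing its edges across $S$ leaves at most $j+1$ *pieces*. Partition the pieces on one side of $S$ into two nonempty groups, with unions $A$ and $A'$. Since $S$ is a minimum cut,
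$$\mathrm{cut}_H(A)+\mathrm{cut}_H(A')-\mathrm{cut}_H(A\cup A')\ge\lambda_H\ge\Lambda.$$
Only hyperedges meeting both $A$ and $A'$ contribute to the left side, and each contributes at most $2W$. So $G$ has at least $\Lambda/(2W)$ edges between $A$ and $A'$.

It follows that the pieces on each side are connected by pairs of pieces that have at least $\Lambda/(2W(j+1)^2)$ edges between them. With probability $\Omega(1)$, the set $R$ contains an edge for each of these $O(1)$ pairs, and contains none of the $O(\Lambda)$ edges of $\delta_G(S)$. Then both sides are connected and at most $j$ links are cut. All links are rigid and have weight zero, so the network represents $S$. ∎
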